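\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\kp}{\mathsf{p}}
\newcommand{\kq}{\mathsf{q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Anisotropic equations with singular measures]{Regularity for anisotropic fully nonlinear\\ equations with singular L\'evy measures}
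\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fully nonlinear integro-differential equations whose order depends on the direction and whose L\'evy measures may be singular. Under the natural ellipticity conditions, we prove a weak Harnack inequality, $C^\gamma$ estimates and, for orders above one, $C^{1,\gamma}$ estimates in each of three cases: the measures are spread out at one fixed resolution, they are homogeneous, or the orders are close to two. For homogeneous measures we also obtain an ABP estimate in $L^p$. Ellipticity alone is not enough: in every dimension and for all orders, the H\"older estimate fails when the ellipticity ratio is large.

\bigskip

\noindent{\sc AMS Subject Classification MSC 2020}: 35R09, 47G20, 35D40, 35B65
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the interior regularity of solutions to
\begin{equation}\label{eq}
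Iu(x):=\inf_a\sup_b L_{\mu_{ab}}u(x)=0,
\end{equation}
where the $\mu_{ab}$ are symmetric measures on $\R^n\setminus\{0\}$ and
$$
L_\mu u(x):=\int\delta(u,x,y)\,d\mu(y),\qquad \delta(u,x,y):=u(x+y)+u(x-y)-2u(x).
$$
Caffarelli, Leit\~ao and Urbano \cite{CLU} treated this equation under the pointwise bounds
\begin{equation}\label{pointwise}
\lambda\nu_\sigma\le\mu_{ab}\le\Lambda\nu_\sigma,\qquad d\nu_\sigma:=\frac{c_\sigma\,dy}{\sum_i|y_i|^{n+\sigma_i}},\qquad 0<\sigma_i<2,
\end{equation}
with $c_\sigma=2/(n+\sigma_{\max})-\kappa_\sigma$ and $\kappa_\sigma=1-\sum_j(n+\sigma_j)^{-1}$. Extending \cite{CS}, they proved a Harnack inequality, a $C^\gamma$ estimate and, for kernels with regular tails, a $C^{1,\gamma}$ estimate, all uniform as $\sigma_{\min}\to2$. Other exponents are considered in \cite{SL}.

Condition \eqref{pointwise} asks for much more than ellipticity. For instance, it excludes every process with independent coordinates when $n\ge2$. Given orders $\alpha_1,\dots,\alpha_n\in(0,2)$, put
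$$
T_r:=\mathrm{diag}\big(r^{2/\alpha_i}\big),\qquad \|y\|:=\max_i|y_i|^{\alpha_i/2},\qquad Q_r(x):=\{y:\|y-x\|<r\},
$$
and $\mu_r(E):=r^2\mu(T_rE)$. The natural ellipticity class $\cG=\cG(\alpha,\lambda,\Lambda)$ consists of the symmetric measures such that
\begin{equation}\label{ell}
\int\min(1,|y|^2)\,d\mu_r\le\Lambda,\qquad \int_{Q_1}(e\cdot y)^2\,d\mu_r\ge\lambda
\end{equation}
for all $r>0$ and all unit vectors $e$. Up to the constants, this says that the Fourier symbol of $-L_\mu$ is comparable to $\sum_i|\xi_i|^{\alpha_i}$. The measures in \eqref{pointwise} have orders $\alpha_i=\kappa_\sigma(n+\sigma_i)$.

Whether \eqref{ell} alone implies a H\"older estimate for equations with measurable coefficients has been an open question, even for equal orders; see \cite{SS} and \cite[Chapter 3]{FR} for the background. Schwab and Silvestre \cite{SS} need the upper bound only on average, but they require a density bounded from below on a fixed portion of every annulus. H\"older estimates for purely singular measures are known for continuous or nearly constant coefficients \cite{BC,FR2}, and for equations in divergence form \cite{DK,CK}.

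We prove that a family $\cL\subset\cG$ satisfies the weak Harnack inequality and the $C^\gamma$ estimate (Theorems \ref{weak harnack} and \ref{holder}) under any \emph{one} of the following hypotheses.
\begin{enumerate}
\item[(H1)] \textit{The measures are spread out at resolution $\eta$:} there is $\vartheta>0$ such that $\mu_r(E+Q_\eta)\ge\vartheta$ for all $\mu\in\cL$, $r>0$ and $E\subset Q_1$ with $|Q_1\setminus E|\le\vartheta$.
\smallskip
\item[(H2)] \textit{The measures are homogeneous:} $\mu_r=\mu$ for all $\mu\in\cL$ and $r>0$.
\smallskip
\item[(H3)] \textit{The orders are close to two:} $\alpha_i\ge2-\eta$ for all $i$.
\end{enumerate}
Here $\eta>0$ depends only on $n,\lambda,\Lambda$, a lower bound for the orders and, in (H1), on $\vartheta$. None of the three requires a density. In particular (Corollary \ref{averaged}), the bounds \eqref{pointwise} can be replaced by
\begin{equation}\label{avg}
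\mu(Q_{2r}\setminus Q_r)\le\Lambda\nu_\sigma(Q_{2r}\setminus Q_r),\qquad
\mu\big(Q_{\eta\|y\|}(y)\big)\ge\lambda\nu_\sigma\big(Q_{\eta\|y\|}(y)\big)
\end{equation}
for all $r>0$ and $y\neq0$, with one fixed $\eta$. This allows purely atomic measures, and the estimates are still uniform as $\sigma_{\min}\to2$. For \eqref{eq} we show that $\partial_iu$ is H\"older continuous whenever $\alpha_i>1$, with no regularity of the measures (Theorem \ref{gradient}). For kernels comparable to that of the fractional Laplacian this is due to Kriventsov \cite{Kr} and Serra \cite{Se}. The full Harnack inequality cannot be expected, since it already fails for some singular stable measures \cite{BS}.

We then answer the general question in the negative (Theorem \ref{counter}). For every $n$ and every $\alpha\in(0,2)^n$, the class $\cG$ admits no estimate for the modulus of continuity once $\Lambda/\lambda$ is large. Thus $\eta$ must depend on $\Lambda/\lambda$ in (H3), and we show that the same is true in \eqref{avg}. The dividing line is visible in the operator
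\begin{equation}\label{axes}
\sum_{i=1}^n\int_\R\delta(u,x,he_i)\,\frac{a_i(x,h)}{|h|^{1+\alpha_i}}\,dh,\qquad 1\le a_i\le\Lambda,\quad n\ge2.
\end{equation}
The H\"older estimate holds for arbitrary coefficients $a_i(x)$, by (H2). It fails for coefficients $a_i(x,h)$, although it holds for the corresponding operators in divergence form \cite{CK}.

There are three main difficulties.

\begin{enumerate}
\item \textit{ABP estimate.} The estimates of ABP type in \cite{CS,CLU} rely on the density of the measures. Under (H2) we prove instead that $\sup u\le C\|f\|_{L^p}$ (Theorem \ref{ABP}), by bounding the entropy of solutions of the adjoint equation. The reason is that the direction of a jump, known to a finite precision, carries a bounded amount of information about the position, and this amount has to be shared among all scales. Integral ABP estimates were found in \cite{GS,Ki} for kernels that are quadratic in $y/|y|$, and Jiang and Xu \cite{JX} showed that they fail for general bounded kernels. The closest argument to ours is that of Hao and Zhang \cite{HZ} for second order kinetic equations, who smooth the adjoint solution and sum the variation of the averaged coefficients over the scales. The preprint \cite{KJ} concerns Krylov and ABP estimates for jump measures comparable to one fixed, possibly singular, stable measure. In (H2) there is no reference measure, the orders may differ, and the constants are uniform as the orders tend to two.

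\medskip

\item \textit{Estimate in measure.} Under (H1) or (H3), touching a supersolution as in \cite{Si} or \cite{Sa} only shows that an $\eta$-neighbourhood of a sublevel set is large. We prove that such an estimate improves itself: if it holds for one sufficiently small $\eta$, then it holds for the sublevel set (Lemma \ref{improve}). This gives a necessary and sufficient condition for the weak Harnack inequality.

\medskip

\item \textit{Counterexample.} As in \cite{JX}, we let the jumps of each length depend on the position at the same scale. We use them to drive the digits of $x$ towards one of two patterns, according to which pattern is already dominant. Explicit supersolutions show that the dominant pattern persists, and both patterns occur in every open set.
\end{enumerate}

Section \ref{prelim} contains the definitions and some elementary facts. The ABP estimate is proved in section \ref{sec abp} and a barrier is built in section \ref{sec barrier}. Section \ref{sec harnack} contains the regularity theorems and section \ref{sec counter} the counterexamples.

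\section{Ellipticity and viscosity solutions}\label{prelim}

Fix $\alpha_0\in(0,1]$ and let $\alpha_0\le\alpha_i<2$. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda,\alpha_0$. The gauge $\|\cdot\|$ satisfies the triangle inequality, and we use it to measure distances in $\R^n$. We have $\|T_ry\|=r\|y\|$, $Q_1=(-1,1)^n$ and $|Q_r|=2^nr^d$, where $d:=\sum_i2/\alpha_i\le2n/\alpha_0$. We fix $\chi\in C_c^\infty(Q_1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]^n\supset\overline{Q_{1/2}}$.

For $\mu\in\cG$, the upper bound in \eqref{ell} gives $|L_\mu\varphi|\le C\|\varphi\|_{C^2(\R^n)}$ and
\begin{equation}\label{tails}
\mu(\R^n\setminus Q_r)\le\Lambda r^{-2}\quad(r>0),\qquad \int_{Q_r}|y|^2d\mu\le n\Lambda r^{4/\alpha_{\max}-2}\quad(r\le1).
\end{equation}
Rescaling so that $|T_r\xi|=n^{-1/2}$, we also find
\begin{equation}\label{symbol}
c\|\xi\|^2\le\int(1-\cos\xi\cdot y)\,d\mu(y)\le C\|\xi\|^2.
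\end{equation}

Let $\cL\subset\cG$ be a nonempty family containing the $\mu_{ab}$, and set
$$
M^+u:=\sup_{\mu\in\cL}L_\mu u,\qquad M^-u:=\inf_{\mu\in\cL}L_\mu u.
$$
All our hypotheses are invariant under $\mu\mapsto\mu_r$, so we assume that $\cL$ is invariant too. Then $M^\pm[u(x_0+T_r\cdot)]=r^2(M^\pm u)(x_0+T_r\cdot)$.

\begin{definition}
Let $u$ be a bounded Borel function on $\R^n$, lower semicontinuous in an open set $\Omega$. We write $Iu\le f$ in $\Omega$ if the following holds. Whenever a $C^2$ function $\varphi$ touches $u$ from below at $x$ in $\overline{Q_r(x)}\subset\Omega$, the function $v$ equal to $\varphi$ in $Q_r(x)$ and to $u$ elsewhere satisfies $Iv(x)\le f(x)$. Subsolutions are defined symmetrically, and the same definitions apply to $M^\pm$.
\end{definition}

\begin{remark}\label{rules}
Let $\varphi\in C_b^2(\R^n)$ and $M^-u\le f$ in $\Omega$. Then $M^-(u+\varphi)\le f+M^+\varphi$. If $u-\varphi$ has a global minimum at $x\in\Omega$, then $M^-\varphi(x)\le f(x)$. By \eqref{tails}, changing $u$ by at most $K$ outside $Q_r(x)$ changes any of our operators at $x$ by at most $2\Lambda Kr^{-2}$.
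\end{remark}

The next fact is standard for kernels \cite{CS}. We check that singular measures cause no trouble.

\begin{lemma}\label{difference}
Let $u,v$ be bounded and uniformly continuous in $\R^n$, with $Iu\ge-C_0$ and $Iv\le C_0$ in $\Omega$. Then $M^+(u-v)\ge-2C_0$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $\varphi$ touch $u-v$ from above at $x_0$ in $\overline{Q_r(x_0)}$. We may assume the contact is strict. The maximum points $(x_\epsilon,x'_\epsilon)$ of $u(x)-v(x')-\varphi(x)-|x-x'|^2/\epsilon$ in $\overline{Q_r(x_0)}\times\overline{Q_r(x_0)}$ tend to $(x_0,x_0)$. For small $\epsilon$ and $y\in Q_{r/2}$,
$$
D_\epsilon(y):=\delta(u,x_\epsilon,y)-\delta(v,x'_\epsilon,y)\le\delta(\varphi,x_\epsilon,y).
$$
Use the two inequalities with test functions in $Q_\rho(x_\epsilon)$ and $Q_\rho(x'_\epsilon)$, subtract, and let $\rho\to0$. By \eqref{tails},
$$
-2C_0\le\sup_{\mu\in\cL}\Big(\int_{Q_{r/2}}\delta(\varphi,x_\epsilon,y)\,d\mu+\int_{\R^n\setminus Q_{r/2}}D_\epsilon\,d\mu\Big).
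$$
As $\epsilon\to0$, $D_\epsilon\to\delta(u-v,x_0,\cdot)$ uniformly. Since $u-v\le\varphi$ in $Q_r(x_0)$, the claim follows.
\end{proof}

\section{An ABP estimate for homogeneous measures}\label{sec abp}

In this section we assume (H2). For $\theta\in\Sigma:=\partial Q_1$ let
$$
L_\theta u(x):=c(\theta)\int_0^\infty\delta(u,x,T_r\theta)\,\frac{dr}{r^3},
$$
where $c(\theta)\in(0,2]$ is chosen so that the L\'evy measure of $L_\theta$ gives $\min(1,|y|^2)$ integral one. Put $L_\zeta:=\int L_\theta\,d\zeta(\theta)$. Let $\cZ$ be the convex set of probability measures $\zeta$ on $\Sigma$ for which the L\'evy measure of $L_\zeta$ lies in $\cG(\alpha,\lambda/\Lambda,1)$. By polar coordinates, each $L_\mu$ with $\mu\in\cL$ equals $tL_\zeta$ for some $\zeta\in\cZ$ and $t\in[\lambda,\Lambda]$.

We work with the weight $w(y):=(1+|y|)^{\alpha_0/4}$ and the space
$$
X:=\Big\{\psi:\ \|\psi\|_X:=\int|\psi|w<\infty,\quad\int\psi=0\Big\}.
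$$
For $k\in\Z$ write $\psi^{(k)}(x):=2^{kd}\psi(T_{2^k}x)$. Let $\kp(x):=\prod_i(\pi(1+x_i^2))^{-1}$, and let $\kq$ be the product of the Cauchy densities with scales $1-2^{-2/\alpha_i}\in[\frac12,1]$. Then $\kp^{(k)}=\kp^{(k+1)}*\kq^{(k)}$. The functions $\psi_i:=(\partial_i\kq)^{(-1)}$ stay in a compact subset of $X$ as $\alpha$ varies.

\begin{lemma}\label{dictionary}
Given $\epsilon>0$, there are a finite set $\cD$ of Schwartz functions and a constant $C_\epsilon$, depending only on $\epsilon$ and universal quantities, such that:
\begin{enumerate}
\item for each $\zeta\in\cZ$ and each $i$, some $\varphi\in\cD$ satisfies $\|L_\zeta\varphi-\psi_i\|_X\le\epsilon$;
\item there are nested finite Borel partitions $\Pi_j$ of $\Sigma$, $j\ge1$, with $\log\#\Pi_j\le C_\epsilon j^2$, such that $\|L_\theta\varphi-L_{\theta'}\varphi\|_X\le2^{-j}$ if $\varphi\in\cD$ and $\theta,\theta'$ lie in the same cell of $\Pi_j$;
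\item the functions $L_\theta\varphi$, $\varphi\in\cD$, stay in a compact subset of $X$ as $\theta$ and $\alpha$ vary.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $w(y)^2\le C(1+\|y\|)$. Hence, for a Schwartz function $\varphi$, both $L_\theta\varphi$ and its gradient are bounded in $L^1(w^2)$, uniformly in $\theta$ and $\alpha$. The same holds for $L_\zeta\varphi$. These families are therefore precompact in $X$, which gives (3).

Let $\Gamma$ be a Gaussian and let $\mathcal K$ be the closure of the set of all $L_\zeta\Gamma$, as $\alpha$ and $\zeta\in\cZ$ vary. By \eqref{symbol}, the Fourier transform of any $\kappa\in\mathcal K$ vanishes only at the origin. Wiener's lemma for the algebra $L^1(w)$ \cite{RS} states that if $\hat\kappa\ne0$ on a compact set, then $\hat\kappa\hat\phi=1$ on that set for some $\phi\in L^1(w)$. So $\kappa*L^1(w)$ contains every $\psi$ with $\hat\psi\in C_c^\infty(\R^n\setminus\{0\})$. Such $\psi$ are dense in $X$, because a function of size $O(w)$ that annihilates them is a polynomial, hence a constant. Thus $\kappa*C_c^\infty$ is dense in $X$. The condition $\|\kappa*\phi-\psi\|_X<\epsilon$ is open in $(\kappa,\psi)$, so by compactness finitely many $\phi\in C_c^\infty$ suffice. The functions $\varphi=\Gamma*\phi$ satisfy (1).

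For (2), let $0<t<1$ and split the integral defining $L_\theta\varphi$ at $r=t$ and $r=1/t$. By Taylor's formula, the first part is within $C_\epsilon t$ in $X$ of $\mathrm{tr}(A_\theta D^2\varphi)$, for a matrix with $|A_\theta|\le n$. The last part has norm at most $C_\epsilon t$. The middle part is $c(\theta)$ times a map $\Sigma\to X$ with Lipschitz norm at most $C_\epsilon t^{-C}$. So $\{L_\theta\varphi:\theta\in\Sigma\}$ is covered by $C_\epsilon t^{-C}$ balls of radius $C_\epsilon t$. Take $t$ proportional to $2^{-j}$ and form common refinements.
\end{proof}

Let $f\ge0$ be bounded with compact support. Set $f_k:=f*\kp^{(k)}$, $H(f):=\int f\log f$, and
$$
a_k(f):=H(f_{k+1})-H(f_k),\qquad A(f):=\|f\|_1+\sum_{k\ge0}a_k(f).
$$
The $f_k$ with $k\ge0$ are bounded by a fixed multiple of $\kp$. So, by dominated convergence, $A(f)=\|f\|_1+H(f)-H(f_0)<\infty$.

We compare $A(f)$ with a square function built from
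$$
\Phi(h,g):=\frac{h^2}{g+|h|},\qquad h\in\R,\ g>0.
$$
This function is convex and homogeneous of degree one, hence subadditive in $(h,g)$. Moreover $\Phi(h,g)\le\min(|h|,h^2/g)$ and
$$
\Phi(h+h',g)\le2\Phi(h,g)+2\Phi(h',g),\qquad \Phi(a-b,b)\le4(\sqrt a-\sqrt b)^2.
$$

\begin{lemma}\label{square}
There are functions $\cE_k\ge0$ with $\sum_{k\ge0}\int\cE_k\le CA(f)$ such that, for all $\psi\in X$ with $\|\psi\|_X\le1$,
\begin{equation}\label{sq upper}
\Phi(\psi^{(k)}*f_k,f_k)\le C\|\psi\|_X\,\cE_k+C(|\psi|w)^{(k)}*\cE_k\quad\text{in }\R^n.
\end{equation}
Conversely,
\begin{equation}\label{sq lower}
A(f)\le C\|f\|_1+C\sum_{i=1}^n\sum_{k\ge0}\int\Phi(\psi_i^{(k)}*f_k,f_k).
\end{equation}
\end{lemma}

\begin{proof}
The explicit form of $\kp$ shows that $f_{k+1}$ and $f_k$ are comparable and that
\begin{equation}\label{cauchy}
f_k(x-y)\le C(1+|T_{2^k}y|)^{2n}f_k(x).
\end{equation}
Let $\ell(a,b):=a\log(a/b)-a+b$. Since $f_k=\kq^{(k)}*f_{k+1}$,
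\begin{equation}\label{increment}
a_k(f)=\iint\kq^{(k)}(y)\,\ell\big(f_{k+1}(x-y),f_k(x)\big)\,dy\,dx.
\end{equation}
We have $(\sqrt a-\sqrt b)^2\le\ell(a,b)\le C\log(2+a/b)(\sqrt a-\sqrt b)^2$. Therefore
$$
e_k(x):=\int\kq^{(k)}(y)\big(\sqrt{f_{k+1}(x-y)}-\sqrt{f_k(x)}\big)^2dy
$$
satisfies $\int e_k\le a_k(f)\le C\|f\|_1$ for all $k\in\Z$. The functions $\cE_k:=\sum_{j\ge0}(j+1)^{-3}e_{k-j}$ then satisfy $\sum_{k\ge0}\int\cE_k\le CA(f)$.

If $\rho\le C\kq^{(k)}$ is a probability density, convexity gives $(\sqrt{\rho*f_{k+1}}-\sqrt{f_k})^2\le Ce_k$. Choosing for $\rho$ the density $\kq^{(k)}*\kq^{(k-1)}$, or a translate of $\kq^{(k)}$, we get
$$
\big|\sqrt{f_{k-1}(x)}-\sqrt{f_k(x)}\big|+\big|\sqrt{f_k(x')}-\sqrt{f_k(x)}\big|\le C\sqrt{e_k(x)}\quad\text{if }\|x-x'\|\le2^{-k}.
$$
Given $y$, let $J\ge0$ be the least integer with $\|y\|\le2^{J-k}$. Pass from level $k$ to level $k-J$ at the points $x$ and $x-y$, and compare them there. Since $(J+1)^4\le Cw(T_{2^k}y)$, the Cauchy--Schwarz inequality gives
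\begin{equation}\label{two point}
\big(\sqrt{f_k(x-y)}-\sqrt{f_k(x)}\big)^2\le Cw(T_{2^k}y)\big(\cE_k(x)+\cE_k(x-y)\big).
\end{equation}
Now $\psi^{(k)}*f_k(x)=\int\psi^{(k)}(y)(f_k(x-y)-f_k(x))\,dy$, and \eqref{sq upper} follows from Jensen's inequality.

For \eqref{sq lower}, put $\omega(z):=\|\sqrt{f_{k+1}}(\cdot-T_{2^{-k}}z)-\sqrt{f_{k+1}}\|_2^2$. By \eqref{cauchy}, \eqref{increment} and convexity,
$$
a_k(f)\le C\iint\kq(y)\kq(y')\log(2+|y|)\,\omega(y-y')\,dy\,dy'.
$$
Use \eqref{two point} where $|y-y'|>R$, and the gradient of $\sqrt{f_{k+1}}$ elsewhere. This yields
$$
a_k(f)\le C_R\int\frac{|T_{2^{-k-1}}\nabla f_{k+1}|^2}{f_{k+1}}+\epsilon_R\int\cE_{k+1},
$$
where $\epsilon_R\to0$ at a universal rate as $R\to\infty$. The $i$-th component of $T_{2^{-k-1}}\nabla f_{k+1}$ is $\psi_i^{(k+2)}*f_{k+2}$, and its modulus is at most $Cf_{k+2}$. So the first integrand is at most $C\sum_i\Phi(\psi_i^{(k+2)}*f_{k+2},f_{k+2})$. Sum over $k$, and fix $R$ so large that the last term is absorbed.
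\end{proof}

Let $\mathcal F$ be the set of measures $dF(x,\theta)=d\zeta_x(\theta)\,dG(x)$ on $\overline{Q_1}\times\Sigma$, where $G\ge0$ has mass at most one and $\zeta_x\in\cZ$. The condition on $\zeta_x$ is a family of closed linear inequalities for $F$, so $\mathcal F$ is convex and weakly compact. We call $F\in\mathcal F$ an \emph{adjoint solution} if
\begin{equation}\label{adjoint}
\Big|\int L_\theta v(x)\,dF(x,\theta)\Big|\le\|v\|_\infty\qquad\text{for all }v\in C_b^2(\R^n).
\end{equation}
The next lemma is the heart of this section.

\begin{lemma}[Entropy bound]\label{entropy}
If $F$ is an adjoint solution, then $G$ has a density $g$, and $H(g)\le C$ with $C$ universal.
\end{lemma}

\begin{proof}
Mollification in $x$ preserves \eqref{adjoint} and the condition $\zeta_x\in\cZ$, and it enlarges the support only slightly. By lower semicontinuity of the entropy, we may assume that $G$ has a bounded density $g\not\equiv0$ with compact support. Since $g_0\le1$, we have $H(g)\le A(g)$, and it suffices to bound $A(g)$.

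For a sequence of functions $h=(h_k)_{k\ge0}$, put $\cN(h):=\sum_k\int\Phi(h_k,g_k)$. Let $\epsilon\in(0,\frac14)$, and take $\cD$ and $\Pi_j$ from Lemma \ref{dictionary}. Constants $C$ will not depend on $\epsilon$.

\medskip
\noindent\textit{Step 1: the information in a partition.}
For $P\subset\Sigma$ let $f^P$ be the density of $F(\cdot\times P)$. Given a finite partition $\Pi$, we discard its null cells and consider the probability vectors $z_k:=(f_k^P/g_k)_{P\in\Pi}$. The numbers
$$
s_k:=\sum_PH(f_k^P)-H(g_k)=\int g_k\sum_Pz_k^P\log z_k^P
$$
lie in $[-\log\#\Pi,0]$. Hence
\begin{equation}\label{info1}
\sum_{P\in\Pi}A(f^P)\le A(g)+\log\#\Pi.
\end{equation}
By \eqref{increment},
$$
s_k-s_{k-1}=\iint\kq^{(k-1)}(x-x')\,g_k(x')\sum_Pz_k^P(x')\log\frac{z_k^P(x')}{z_{k-1}^P(x)}\,dx'dx.
$$
Pinsker's inequality bounds the sum over $P$ from below by $\frac12|z_k(x')-z_{k-1}(x)|_1^2$, where $|\cdot|_1$ is the $\ell^1$ norm. Thus
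\begin{equation}\label{info2}
\sum_{k\ge0}\iint\kq^{(k-1)}(x-x')\,g_k(x')\,|z_k(x')-z_{k-1}(x)|_1^2\,dx'dx\le2\log\#\Pi.
\end{equation}

\medskip
\noindent\textit{Step 2: reduction to finitely many directions.}
Choose a point $\theta_P$ in each cell $P$. For $\varphi\in\cD$ define
$$
U_{j,k}:=\sum_{P\in\Pi_j}(L_{\theta_P}\varphi)^{(k)}*f_k^P.
$$
As $j\to\infty$, $U_{j,k}$ converges in $L^1$ to
$$
U_{\infty,k}=\int\big((L_\theta\varphi)^{(k)}*\kp^{(k)}\big)(\cdot-x)\,dF(x,\theta).
$$
Homogeneity gives $(L_\theta\varphi)^{(k)}=4^{-k}L_\theta(\varphi^{(k)})$. So \eqref{adjoint} implies $\|U_{\infty,k}\|_1\le4^{-k}\|\varphi\|_1$, and $\cN(U_\infty)\le C_\epsilon$.

The function $2^j(U_{j+1,k}-U_{j,k})$ has the form $\sum_{P\in\Pi_{j+1}}\psi_P^{(k)}*f_k^P$ with $\|\psi_P\|_X\le1$. By the subadditivity of $\Phi$, \eqref{sq upper} and \eqref{info1},
$$
\cN\big(2^j(U_{j+1}-U_j)\big)\le C\sum_{P\in\Pi_{j+1}}A(f^P)\le CA(g)+C_\epsilon j^2.
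$$
Sum over $j\ge J$ with weights $2^{-j}$. By convexity, $\cN(U_J)\le C2^{-J}A(g)+C_\epsilon$.

Fix $J$ with $2^{-J}\#\cD\le\epsilon$, and let $\Pi=\Pi_J$. By compactness, there is $R$, depending only on $\epsilon$ and universal quantities, and there are $\kappa_P^\varphi,\tilde\psi_i\in X$, bounded by $R$ and supported in $[-R,R]^n$, such that
$$
\|\kappa_P^\varphi-L_{\theta_P}\varphi\|_X\le2^{-J},\qquad\|\tilde\psi_i-\psi_i\|_X\le\epsilon.
$$
Put $V_k^\varphi:=\sum_{P\in\Pi}(\kappa_P^\varphi)^{(k)}*f_k^P$. Estimating $V^\varphi-U_J$ in the same way, we obtain
\begin{equation}\label{V}
\sum_{\varphi\in\cD}\cN(V^\varphi)\le C\epsilon A(g)+C_\epsilon.
\end{equation}

\medskip
\noindent\textit{Step 3: freezing the coefficients.}
For each $k\ge0$, tile $\R^n$ by translates $S$ of $T_{2^{-k}}[0,R)^n$, and let $3S$ be the union of $S$ and its neighbours. For $x\in S$ and $x'\in3S$ we have $\kq^{(k-1)}(x-x')\ge c_\epsilon/|S|$. By \eqref{info2}, we can choose $x_S\in S$ so that $z_S:=z_{k-1}(x_S)$ satisfies
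\begin{equation}\label{freeze}
\sum_k\sum_S\int_{3S}g_k\,|z_k-z_S|_1^2\le C_\epsilon.
\end{equation}
Here $z_S^P=\zeta_S(P)$, where $\zeta_S\in\cZ$ is the average of the $\zeta_x$ with weight $\kp^{(k-1)}(x_S-x)g(x)$.

Fix $i$, and choose $\varphi=\varphi_S\in\cD$ with $\|L_{\zeta_S}\varphi-\psi_i\|_X\le\epsilon$. Then $r_S:=\tilde\psi_i-\sum_Pz_S^P\kappa_P^\varphi$ is supported in $[-R,R]^n$ and $\|r_S\|_X\le4\epsilon$. On $S$ we write
\begin{align*}
\psi_i^{(k)}*g_k={}&(\psi_i-\tilde\psi_i)^{(k)}*g_k+r_S^{(k)}*g_k\\
&+\sum_P(\kappa_P^\varphi)^{(k)}*\big((z_S^P-z_k^P)g_k\big)+V_k^\varphi.
\end{align*}
Apply $\int_S\Phi(\cdot,g_k)$ to each term and sum over $S$ and $k$. By \eqref{sq upper}, the first term contributes at most $C\epsilon A(g)$. The second contributes at most $C\epsilon\sum_{k,S}\int_{3S}\cE_k\le C\epsilon A(g)$. For the third, use $\Phi(h,g)\le h^2/g$ and Cauchy--Schwarz. By \eqref{cauchy}, $g_k$ varies on $3S$ by a factor of at most $C_\epsilon$, so \eqref{freeze} bounds this contribution by $C_\epsilon$. The fourth term is controlled by \eqref{V}.

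Now \eqref{sq lower} gives $A(g)\le C\epsilon A(g)+C_\epsilon$. A universal choice of $\epsilon$ finishes the proof.
\end{proof}

We return from adjoint solutions to supersolutions by duality.

\begin{lemma}\label{duality}
Let $f\in C(\overline{Q_1})$, and let $s$ exceed the supremum of $\int f\,dG$ over all adjoint solutions. Then there is $v\in C_b^2(\R^n)$ such that $\|v\|_\infty\le s$ and $L_\zeta v\le s-f$ in $\overline{Q_1}$ for all $\zeta\in\cZ$.
\end{lemma}

\begin{proof}
The function $\mathcal J(v,F):=\|v\|_\infty+\int(f+L_\theta v)\,dF$ is convex and continuous in $v\in C_b^2$. It is affine and continuous in $F$ on the compact convex set $\mathcal F$. By the minimax theorem \cite{Sion}, $\inf_v\max_F\mathcal J=\max_F\inf_v\mathcal J$. The inner infimum is $\int f\,dG$ if \eqref{adjoint} holds, and $-\infty$ otherwise. So some $v$ has $\mathcal J(v,F)\le s$ for all $F\in\mathcal F$. Take $F=0$, and then take $G$ to be a unit point mass.
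\end{proof}

\begin{corollary}\label{small set}
Given $\epsilon>0$, there is $c_\epsilon>0$ with the following property. For each compact $E\subset\overline{Q_{1/2}}$ with $|E|\le c_\epsilon$, there is $v\in C_c^2(Q_1)$ such that
$$
|v|\le C\epsilon,\qquad L_\zeta v\le C\epsilon\one_{Q_1}-\one_E\quad\text{in }\R^n,\quad\text{for all }\zeta\in\cZ.
$$
\end{corollary}

\begin{proof}
Take a continuous $f$ with $\one_E\le f\le1$ and $\int f\le2c_\epsilon$. For an adjoint solution and $t>0$, Young's inequality and Lemma \ref{entropy} give
$$
t\int fg\le H(g)+\int_{Q_1}e^{tf}\le C+2e^tc_\epsilon.
$$
For $t$ large and then $c_\epsilon$ small, Lemma \ref{duality} applies with $s=\epsilon$ and provides a function $v_0$. Let $\Theta$ be smooth and concave, with $\Theta=0$ on $[-\epsilon,\infty)$ and $\Theta'=1$ on $(-\infty,-2\epsilon]$. Put $h=v_0-3\epsilon\chi$ and $v=\Theta(h)$. By concavity, $L_\zeta v\le\Theta'(h)L_\zeta h$. The factor $\Theta'(h)\in[0,1]$ equals one on $E$ and vanishes outside the support of $\chi$.
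\end{proof}

The passage from small sets to a power bound is a covering argument, in the spirit of \cite{FS}.

\begin{theorem}[ABP estimate]\label{ABP}
Assume {\rm(H2)}. There are universal constants $p<\infty$ and $C$ with the following property. Let $0\le f\in C(\overline{Q_1})$, and let $u$ be bounded and upper semicontinuous in $\overline{Q_1}$. If $M^+u\ge-f$ in $Q_1$ and $u\le0$ in $\R^n\setminus Q_1$, then
$$
\sup_{Q_1}u\le C\|f\|_{L^p(Q_1)}.
$$
\end{theorem}

\begin{proof}
Fix an adjoint solution and a compact set $E$ with $|E|>0$. Let $\Omega$ be the union of the boxes $Q_r(x)$ in which $E$ has density greater than $3^{-d}2^{-n}c_\epsilon$. Then $\Omega$ contains almost all of $E$, and $|\Omega|\le C_\epsilon|E|$ by Vitali's lemma. Take a Whitney covering of $\Omega$, that is, boxes $Q_{r_j}(x_j)$ with $r_j=\frac12\dist(x_j,\R^n\setminus\Omega)$ and universally bounded overlap, such that the $Q_{r_j/2}(x_j)$ cover $\Omega$.

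Since $Q_{3r_j}(x_j)\not\subset\Omega$, we have $|E\cap Q_{r_j}(x_j)|\le c_\epsilon r_j^d$. Corollary \ref{small set}, rescaled to $Q_{r_j}(x_j)$ and applied to $E\cap\overline{Q_{r_j/2}(x_j)}$, gives functions $v_j$ with $|v_j|\le Cr_j^2\le C|\Omega|^{2/d}$. Inserting finite sums of the $v_j$ in \eqref{adjoint}, we get
$$
G(E)\le C\epsilon\,G(\Omega)+C|\Omega|^{2/d}.
$$
Fix $\epsilon$ with $C\epsilon\le\frac12$. Then $\omega(t):=\sup_{|E|\le t}G(E)\le1$ satisfies $\omega(t)\le\frac12\omega(Ct)+Ct^{2/d}$. By iteration, $\omega(t)\le Ct^{2/p}$ for a universal $p$. Consequently
$$
\int f\,dG\le\int_0^\infty\min\big(1,C\|f\|_p^2\,t^{-2}\big)\,dt\le C_1\|f\|_p.
$$

Let $s>C_1\|f\|_p/\lambda$, and let $v$ be given by Lemma \ref{duality} for $f/\lambda$. Choose a radially nonincreasing $b\in C_b^2(\R^n)$ equal to $-|x|^2$ for $|x|\le3\sqrt n$. For $x\in\overline{Q_1}$ we have $\delta(b,x,y)\le-2|y|^2\one_{Q_1}(y)$, so $L_\zeta b(x)\le-2\lambda/\Lambda$. Hence $V:=v+s\Lambda b/\lambda$ satisfies $M^+V<-f$ in $\overline{Q_1}$. Therefore $u-V$ has no global maximum in $Q_1$, and $\sup u\le2\|V\|_\infty\le Cs$.
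\end{proof}

\section{A barrier for general measures}\label{sec barrier}

In this section we only use \eqref{ell}. The barrier is not radial. When the orders are far apart, the curvature of a sphere in one direction can dominate the slope in another, so we use flatter level sets.

\begin{lemma}\label{barrier}
Given $\kappa\in(0,1)$, there is $\Psi\in C_b^2(\R^n)$, bounded in terms of $\kappa$ and universal quantities, such that
\begin{enumerate}
\item $\Psi\ge2$ in $Q_1$, and $\{\Psi\ge0\}$ is a compact subset of $Q_2$;
\item $M^-\Psi\ge2$ in $Q_2\setminus Q_\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an even $m>2/\alpha_0$ with $2^m>n+1$, and $K$ with $\lambda K^2=2\Lambda+2$. Let $g(x):=\sum_ix_i^m$. We take for $\Psi$ a multiple of $e^{-pg}-e^{-p(n+1)}$, with $p$ large. Only (2) needs proof.

For $x\in Q_2\setminus Q_\kappa$ we have $|\nabla g(x)|\ge c_\kappa$. Define $r$ and a unit vector $e$ by $pT_r\nabla g(x)=Ke$. As $p\to\infty$, $r\to0$ uniformly, and $p\le C_\kappa r^{-2/\alpha_0}$. With $t_i:=r^{2/\alpha_i}\le r$, it follows that $pt_i^m\to0$ and
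$$
pt_i^2|x_i|^{m-2}=\big(pt_i|x_i|^{m-1}\big)^{\frac{m-2}{m-1}}\big(pt_i^m\big)^{\frac1{m-1}}\to0.
$$
So $h(y):=p\,(g(x+T_ry)-g(x))$ satisfies $h-Ke\cdot y\to0$ in $C^2(\overline{Q_1})$, uniformly in $x$ and $\alpha$. Outside $Q_1$ we use $\delta(e^{-h},0,y)\ge-2$. For $\mu\in\cG$ and $p$ large,
$$
r^2e^{pg(x)}L_\mu e^{-pg}(x)\ge\int_{Q_1}\big(2\cosh(Ke\cdot y)-2\big)\,d\mu_r-1-2\Lambda\ge1.
$$
Since $r\le1$, we get $M^-e^{-pg}\ge e^{-pg}$ in $Q_2\setminus Q_\kappa$.
\end{proof}

\begin{corollary}\label{spread}
Given $\kappa\in(0,1)$, there is $C_\kappa\ge1$ with the following property. Let $t>0$, $u\ge0$ in $\R^n$, $M^-u\le tr^{-2}$ in $Q_{5r}(x)$ and $\inf_{Q_r(x)}u\le t$. Then every box $Q_{\kappa r}(z)$ with $z\in Q_r(x)$ contains a point where $u\le C_\kappa t$.
\end{corollary}

\begin{proof}
The function $v=u(z+T_{2r}\cdot)/(4t)$ satisfies $M^-v\le1$ in $Q_2$ and $\inf_{Q_1}v\le1$. Let $\Psi$ be the barrier for $\kappa/2$. Then $v-\Psi$ has a negative global minimum at a point of $Q_2$. By (2), this point lies in $Q_{\kappa/2}$.
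\end{proof}

\section{Weak Harnack inequality and regularity}\label{sec harnack}

We measure sublevel sets at a finite resolution, writing
$$
[u\le t]_\eta:=\{u\le t\}+Q_\eta.
$$

\begin{definition}
Let $\eta,\varsigma>0$ and $M\ge1$. The family $\cL$ has property $\mathrm P(\eta,M,\varsigma)$ if $|[u\le M]_\eta\cap Q_2|\ge\varsigma$ whenever
\begin{equation}\label{normal}
u\ge0\ \text{ in }\R^n,\qquad u(0)\le1,\qquad M^-u\le1\ \text{ in }Q_3.
\end{equation}
\end{definition}

We first check that the covering argument of Krylov and Safonov loses no resolution.

\begin{lemma}\label{decay}
Assume $\mathrm P(\eta,M,\varsigma)$. If $u\ge0$ in $\R^n$, $\inf_{Q_1}u\le1$ and $M^-u\le1$ in $Q_{21}$, then
$$
|Q_1\setminus[u\le t]_\eta|\le Ct^{-\varepsilon}\qquad\text{for all }t>0.
$$
The constants $C,\varepsilon>0$ depend on $M$, $\varsigma$ and universal quantities, but not on $\eta$.
\end{lemma}

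\begin{proof}
Let $K$ be the constant of Corollary \ref{spread} for $\kappa=1/16$. For $t\ge16$ put $U=[u\le t]_\eta$ and $U'=[u\le KMt]_\eta$. Let $x\in Q_1\setminus U'$ and $\rho:=\dist(x,\{u\le t\})\in(0,2)$. By Corollary \ref{spread} with $r=2\rho$, each box of radius $\rho/8$ centred in $Q_{2\rho}(x)$ meets $\{u\le Kt\}$. Applied to the box centred at $x\notin U'$, this shows that $\eta\le\rho/8$. Hence $Q_{\rho/2}(x)$ is disjoint from $U$.

The set $Q_{\rho/2}(x)\cap Q_1$ contains a box $Q_{\rho/4}(x')$. Choose $z\in Q_{\rho/8}(x')$ with $u(z)\le Kt$, and apply $\mathrm P(\eta,M,\varsigma)$ to $u(z+T_{\rho/16}\cdot)/(Kt)$. We obtain
$$
|Q_{\rho/2}(x)\cap Q_1\cap(U'\setminus U)|\ge\varsigma(\rho/16)^d.
$$
Vitali's lemma gives $|Q_1\setminus U'|\le C\varsigma^{-1}|Q_1\cap(U'\setminus U)|$. So $(1+c\varsigma)|Q_1\setminus U'|\le|Q_1\setminus U|$, and we iterate.
\end{proof}

The following lemma is what allows us to dispense with densities.

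\begin{lemma}[Self-improvement]\label{improve}
Given $M\ge1$ and $\varsigma>0$, put $\varsigma':=2^{-n-1}5^{-2n/\alpha_0}\varsigma$. There is $\eta_0=\eta_0(M,\varsigma)>0$, otherwise universal, such that $\mathrm P(\eta_0,M,\varsigma)$ implies $\mathrm P(\eta,M+1,\varsigma')$ for every $\eta>0$.
\end{lemma}

\begin{proof}
Let $C,\varepsilon$ be the constants of Lemma \ref{decay} for $M+1$ and $\varsigma'$. Choose $\tau\in(0,1)$ with $C\tau^\varepsilon\le2^{-n-1}|Q_1|$. Let $K$ be a universal bound for $1+|M^\pm\chi|$. Choose $\rho\le1/21$ with $KM\rho^2\le\tau$ and an integer $J\ge M/\tau$, and set $\eta_0:=\rho^J$.

The conclusion holds for $\eta\ge\eta_0$. It is therefore enough to assume $\mathrm P(2\eta,M+1,\varsigma')$ and prove $\mathrm P(\eta,M+1,\varsigma')$. Let $u$ satisfy \eqref{normal}, and let $x\in[u\le M]_{\eta_0}\cap Q_2$. The numbers $m_j:=\inf_{Q_{\rho^j}(x)}u$ satisfy $0\le m_0\le\dots\le m_J\le M$. So $m_{j+1}-m_j\le\tau$ for some $j<J$. Put $s:=\rho^{j+1}$ and
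$$
v:=u-m_j+M\big(1-\chi(T_{\rho^{-j}}(\cdot-x))\big).
$$
Then $v\ge0$ in $\R^n$, $\inf_{Q_s(x)}v\le\tau$, and $M^-v\le KM\rho^{-2j}\le\tau s^{-2}$ in $Q_{21s}(x)$. Apply Lemma \ref{decay} to $v(x+T_s\cdot)/\tau$, with resolution $2\eta$ and $t=1/\tau$. Since $\{v\le1\}\subset\{u\le M+1\}$ and $2\eta s\le\eta$, we get
$$
|Q_s(x)\setminus[u\le M+1]_\eta|\le2^{-n-1}|Q_s|.
$$
As $|Q_s(x)\cap Q_2|\ge2^{-n}|Q_s|$, the set $[u\le M+1]_\eta\cap Q_2$ fills at least the fraction $2^{-n-1}$ of $Q_s(x)$.

By $\mathrm P(\eta_0,M,\varsigma)$, the centres $x$ form a set of measure at least $\varsigma$. Vitali's lemma selects disjoint boxes $Q_s(x)$ of total measure at least $5^{-d}\varsigma$. Hence $|[u\le M+1]_\eta\cap Q_2|\ge\varsigma'$.
\end{proof}

From now on, under (H1), constants may also depend on $\vartheta$.

\begin{lemma}\label{point}
There is a universal $\eta>0$ such that each of {\rm(H1)}, {\rm(H2)}, {\rm(H3)} implies $\mathrm P(\eta_0(M,\varsigma),M,\varsigma)$ for some universal $M$ and $\varsigma$.
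\end{lemma}

\begin{proof}
Let $u$ satisfy \eqref{normal}. Put $\beta:=4\chi(T_2\cdot)$, which is supported in $Q_{1/2}$, and let $K$ be a universal bound for $2+|M^\pm\beta|$.

\medskip
\noindent\textit{Case {\rm(H1)}.} The function $u-\beta$ has a global minimum $m\le-3$ at some $x\in Q_{1/2}$. Let $M:=1+K/\vartheta$ and
$$
E:=\{y\in Q_1:\ x+y\notin[u\le M]_{2\eta}\}.
$$
Take $\psi\in C_b^2$ with $\one_{E+Q_\eta}\le\psi\le\one_{E+Q_{2\eta}}$. Since $u>M$ on $x+E+Q_{2\eta}$, the function $\beta+m+(M-1)\psi(\cdot-x)$ lies below $u$. It follows that it touches $u$ at $x$, and that $\psi(0)=0$. If $|Q_1\setminus E|\le\vartheta$, then $M^-\psi(0)\ge2\vartheta$, which contradicts $M^-u\le1$. So $\mathrm P(2\eta,M,\vartheta)$ holds, and we require $2\eta\le\eta_0(M,\vartheta)$.

\medskip
\noindent\textit{Case {\rm(H2)}.} Let $E:=\{u\le3\}\cap\overline{Q_{1/2}}$. If $|E|$ is below a universal $\varsigma$, a multiple $v$ of the function in Corollary \ref{small set} satisfies $|v|\le1$ in $\R^n$ and $M^+v\le-K$ on $E$. The global minimum of $u-\beta+v$ is at most $-2$, so it is attained in $E$. There $M^-(\beta-v)\ge2$, a contradiction. Thus $|E|\ge\varsigma$, and the property holds at every resolution with $M=3$.

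\medskip
\noindent\textit{Case {\rm(H3)}.} For $\xi$ in a ball of universal radius, $|(\xi\cdot x)\chi(T_{1/2}x)|\le1$. Let $v_\xi$ be the function $u-\beta-(\xi\cdot x)\chi(T_{1/2}x)$ minus its minimum. Then $v_\xi\ge0$, $M^-v_\xi\le C$ in $Q_3$, and $v_\xi$ vanishes at a point $x_\xi\in Q_{1/2}$ with $u(x_\xi)\le2$.

Let $r\le1/20$, and suppose $\|x_\xi-x_{\xi'}\|<2r$. Let $\epsilon\in\{-1,1\}^n$ have the signs of $\xi'-\xi$. By Corollary \ref{spread}, there is $z\in Q_{r/2}(x_{\xi'}+T_r\epsilon)$ with $v_\xi(z)\le Cr^2$. In $Q_1$ the function $v_\xi-v_{\xi'}$ is affine with gradient $\xi'-\xi$, and it is nonnegative at $x_{\xi'}$. Therefore
$$
\tfrac12\sum_ir^{2/\alpha_i}|\xi_i'-\xi_i|\le(\xi'-\xi)\cdot(z-x_{\xi'})\le v_\xi(z)\le Cr^2.
$$
So, for fixed $\xi$, these $\xi'$ lie in a set of measure at most $Cr^{2n-d}$. A maximal $2r$-separated set of points $x_\xi$ thus has at least $cr^{d-2n}$ elements, and
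$$
|[u\le2]_r\cap Q_2|\ge c_1r^{2(d-n)}
$$
with $c_1$ universal. Fix $r=\min(1/20,\eta_0(2,c_1/2))$. Under (H3) with $\eta\le1$ we have $d-n\le n\eta$, so the right-hand side is at least $c_1/2$ if $\eta$ is small.
\end{proof}

In the next three theorems, $\cL\subset\cG$ satisfies one of (H1), (H2), (H3), with the $\eta$ of Lemma \ref{point}.

\begin{theorem}[Weak Harnack inequality]\label{weak harnack}
Let $u\ge0$ in $\R^n$ and $M^-u\le C_0$ in $Q_2$. Then
$$
|\{u>t\}\cap Q_1|\le C\Big(\inf_{Q_1}u+C_0\Big)^\varepsilon t^{-\varepsilon}\qquad\text{for all }t>0,
$$
where $C,\varepsilon>0$ depend only on $n,\lambda,\Lambda,\alpha_0$ and, under {\rm(H1)}, on $\vartheta$.
\end{theorem}

\begin{proof}
By Lemmas \ref{point} and \ref{improve}, Lemma \ref{decay} holds at every resolution with the same constants. Letting the resolution tend to zero and using lower semicontinuity, we obtain the theorem with $Q_{21}$ in place of $Q_2$. A universal number of applications of Corollary \ref{spread} with $r=1/5$ gives $\inf_{Q_{1/21}(z)}u\le C(\inf_{Q_1}u+C_0)$ for all $z\in Q_1$. We conclude by covering $Q_1$ with such boxes and rescaling.
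\end{proof}

\begin{remark}
The proof shows that an arbitrary scale invariant family $\cL\subset\cG$ satisfies the weak Harnack inequality if it has property $\mathrm P(\eta_0(M,\varsigma),M,\varsigma)$ for some $M$ and $\varsigma$. The converse is immediate.
\end{remark}

\begin{theorem}[$C^\gamma$ estimates]\label{holder}
Let $u$ be bounded in $\R^n$ and continuous in $B_1$, with $M^-u\le C_0$ and $M^+u\ge-C_0$ in $B_1$. Then
$$
\|u\|_{C^\gamma(B_{1/2})}\le C\Big(\sup_{\R^n}|u|+C_0\Big),
$$
where $C,\gamma>0$ have the same dependence as in Theorem \ref{weak harnack}.
\end{theorem}

\begin{proof}
By translation and scaling, it suffices to assume that the inequalities hold in $Q_1$ and to prove
\begin{equation}\label{osc}
\omega(r):=\osc_{Q_r}u\le Cr^{\gamma_0}\Big(\sup_{\R^n}|u|+C_0\Big)
\end{equation}
for some $\gamma_0\in(0,1)$. Normalise the last factor to one. Let $R\ge4$ and $r\le1/R$. One of the functions $(u-\inf_{Q_{Rr}}u)^+$ and $(\sup_{Q_{Rr}}u-u)^+$ is at least $\omega(Rr)/2$ on half of $Q_r$. By Remark \ref{rules}, it is a supersolution in $Q_{2r}$ with right-hand side $1+C\sum_{j\ge1}(R^jr)^{-2}\omega(R^{j+1}r)$. Theorem \ref{weak harnack} gives
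$$
\omega(r)\le(1-c)\,\omega(Rr)+r^2+C\sum_{j\ge1}R^{-2j}\omega(R^{j+1}r),
$$
with $c$ and $C$ independent of $R$. Fix $R$ large and then $\gamma_0$ small. The bound $\omega(R^{-k})\le2R^{-k\gamma_0}$ is clear for $k\le0$ and follows for all $k$ by induction.
\end{proof}

\begin{theorem}[$C^{1,\gamma}$ estimates]\label{gradient}
Let $u$ be bounded in $\R^n$ and continuous in $B_1$, with $-C_0\le Iu\le C_0$ in $B_1$. Put $K:=\sup_{\R^n}|u|+C_0$.
\begin{enumerate}
\item If $\alpha_i\ge1+\tau$ with $\tau>0$, then $\partial_iu$ exists and $\|\partial_iu\|_{C^\gamma(B_{1/2})}\le CK$.
\item If $0<\beta\le\alpha_i$ and $\beta<1$, then $|u(x+he_i)-u(x)|\le CK|h|^\beta$ whenever both points lie in $B_{1/2}$.
\end{enumerate}
The constants depend on $\tau$ or $\beta$, and otherwise are as in Theorem \ref{weak harnack}. In particular, $u\in C^{1,\gamma}(B_{1/2})$ if all the orders exceed one.
\end{theorem}

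\begin{proof}
After covering, rescaling and multiplying by a cutoff, we may assume that $u$ is uniformly continuous, $|u|\le1$ in $\R^n$, and $-1\le Iu\le1$ in $Q_1$. We prove the estimates in $Q_{1/2}$. For $h>0$ set
$$
w_h:=u(\cdot+he_i)-u,\qquad\varrho(x):=(1-\|x\|)^+,\qquad m(h):=\sup\varrho^2|w_h|,
$$
and let $l:=\|he_i\|=h^{\alpha_i/2}$. We claim that, for every $N\ge4$ and every $x$,
\begin{equation}\label{incr}
\varrho(x)^2\osc_{Q_{2l}(x)}w_h\le CN^{-\gamma_0}m(h)+CN^2h^{\alpha_i}.
\end{equation}
This is trivial if $\varrho=\varrho(x)<4Nl$. Otherwise, let $w$ equal $w_h$ in $Q_{\varrho/2}(x)$ and zero elsewhere. Then $|w|\le4m(h)\varrho^{-2}$. By Lemma \ref{difference} and Remark \ref{rules}, $M^-w\le C\varrho^{-2}$ and $M^+w\ge-C\varrho^{-2}$ in $Q_{Nl}(x)$. The claim now follows from \eqref{osc}, rescaled to this box.

Since $w_{2h}-2w_h=w_h(\cdot+he_i)-w_h$, we deduce
$$
(2-CN^{-\gamma_0})\,m(h)\le m(2h)+CN^2h^{\alpha_i}.
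$$
For (2), fix $N$ so that $2-CN^{-\gamma_0}>2^\beta$ and iterate.

For (1), take $N=h^{-\tau/4}$ and put $\gamma_1:=\tau\gamma_0/4$. For small $h$,
$$
\frac{m(h)}h\le(1+Ch^{\gamma_1})\frac{m(2h)}{2h}+Ch^{\tau/2},
$$
and so $m(h)\le Ch$. Then \eqref{incr} gives, for $x\in Q_{1/2}$,
$$
\Big|\frac{w_{2h}(x)}{2h}-\frac{w_h(x)}h\Big|+\osc_{Q_{2l}(x)}\frac{w_h}h\le Ch^{\gamma_1}.
$$
Along $h=2^{-k}$, the quotients $w_h/h$ therefore converge uniformly, with error at most $Ch^{\gamma_1}$. The limit is $\partial_iu$, and its oscillation in $Q_{2l}(x)\cap Q_{1/2}$ is at most $Ch^{\gamma_1}$.
\end{proof}

\begin{remark}
By \eqref{symbol}, the functions $u=k^{-\alpha_i}\sin(kx_i)$ satisfy $|Iu|\le C$. So (1) fails for $\alpha_i\le1$, and (2) fails for $\beta>\alpha_i$.
\end{remark}

We now return to the setting of \cite{CLU}.

\begin{corollary}\label{averaged}
Let $0<\sigma_0\le\sigma_i<2$ and $\alpha_i=\kappa_\sigma(n+\sigma_i)$. There is $\eta=\eta(n,\lambda,\Lambda,\sigma_0)>0$ such that Theorems \ref{weak harnack}, \ref{holder} and \ref{gradient} hold for the family of all symmetric measures satisfying \eqref{avg}. The constants depend only on $n,\lambda,\Lambda,\sigma_0$, and on $\tau$ or $\beta$ in Theorem \ref{gradient}.
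\end{corollary}

\begin{proof}
We have $\sigma_{\min}\le\alpha_i<2$. The measure $\nu_\sigma$ is homogeneous, with density comparable to $c_\sigma\|y\|^{-d-2}$. With $\epsilon_j:=(n+\sigma_j)^{-1}-(n+2)^{-1}>0$,
$$
\frac{2-\alpha_i}{n+\sigma_i}=2\epsilon_i+\sum_j\epsilon_j\in[c_\sigma,3c_\sigma].
$$
So $2-\alpha_i$ is comparable to $c_\sigma$, and $\sum_{k\ge0}4^k|T_{2^{-k}}e|^2$ is comparable to $1/c_\sigma$ for every unit vector $e$. Summing over dyadic annuli gives the upper bound in \eqref{ell}.

Let $\eta\le1/16$. Integrating the lower bound in \eqref{avg} over $y\in E$, we get
\begin{equation}\label{thick}
\mu_r(E+Q_\eta)\ge c\,c_\sigma|E|\qquad\text{for }E\subset Q_1\setminus Q_{1/2},
\end{equation}
with $c$ independent of $\eta$. Given $\xi$, let $\epsilon\in\{-1,1\}^n$ have the signs of $\xi$, and take $E=Q_{1/16}(T_{3/4}\epsilon)$. This shows that $\int_{Q_1\setminus Q_{1/2}}(\xi\cdot y)^2d\mu_r\ge c\,c_\sigma|\xi|^2$. Summing over dyadic annuli again gives the lower bound in \eqref{ell}. The resulting ellipticity constants depend only on $n,\lambda,\Lambda,\sigma_0$.

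Hence there is $c_*=c_*(n,\lambda,\Lambda,\sigma_0)>0$ such that (H3) holds if $c_\sigma\le c_*$. If $c_\sigma>c_*$, then \eqref{thick} gives (H1) with a $\vartheta$ that depends only on the same quantities. We choose $\eta$ for this $\vartheta$.
\end{proof}

\section{Counterexamples}\label{sec counter}

In this section constants may depend on the orders. We first reduce the problem to finding two supersolutions that are never small at the same point. Periodic means $\Z^n$-periodic.

\begin{lemma}\label{glue}
Let $\mu\in\cG$ and $L^\pm=L_\mu+R^\pm$. Suppose each $R^\pm$ is a finite sum of operators $a(x)L_\pi$, with $a\ge0$ smooth and periodic and $\pi$ a finite measure. Let $T>0$, and let $W^\pm\ge0$ be smooth and periodic, with
$$
L^\pm W^\pm\le1,\qquad W^+W^->T^2.
$$
Then there are smooth periodic functions $g$ and $u$, with values in $[0,1]$, such that $L:=gL^++(1-g)L^-$ satisfies
$$
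|Lu|\le1,\qquad u\le(1+W^-)/T,\qquad1-u\le(1+W^+)/T.
$$
\end{lemma}

\begin{proof}
Choose $g$ equal to one on $\{W^+\le T\}$ and to zero on the disjoint set $\{W^-\le T\}$. Write $L=L_\mu+R$. For $c$ large, $R+c$ preserves positivity and has norm $c$ on continuous periodic functions, while $(c+1-L_\mu)^{-1}$ has norm $1/(c+1)$. So the equation
$$
u=(c+1-L_\mu)^{-1}\big(g+(R+c)u\big)
$$
has a continuous periodic solution. It is smooth, because $R$ is bounded on every Sobolev space $H^s$ and the resolvent gains $\alpha_{\min}$ derivatives by \eqref{symbol}. Thus $u-Lu=g$. The maximum principle gives $0\le u\le1$, and hence $|Lu|\le1$.

At a positive maximum of $u-(1+W^-)/T$ we would have $W^-<T$. There $g=0$ and $u=L^-u\le L^-W^-/T\le1/T$, which is impossible. The bound for $1-u$ is symmetric.
\end{proof}

Next we build two small sets in $\R/\Z$, each of which can be reached from any point by both ends of one symmetric jump. For an integer $q$, let $(\chi_a)_{a\in\Z/q\Z}$ be a smooth partition of unity on $\R/\Z$, with $\chi_a$ supported in $((a-1)/q,(a+1)/q)$. Fix $\tau:=1/1600$.

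\begin{lemma}\label{pattern}
There are an integer $q$ and a smooth $\psi:\R/\Z\to[-1,1]$ with $|\{\psi\ne0\}|\le\tau$ and the following property. For each $a$ and each sign there is $h_a^\pm\in\{0,\frac1q,\dots,\frac{q-1}q\}$ such that $\psi=\pm1$ within distance $2/q$ of both $a/q+h_a^\pm$ and $a/q-h_a^\pm$.
\end{lemma}

\begin{proof}
Let $\psi=\sum_a\epsilon_a\chi_a$, where the $\epsilon_a$ are independent, equal to $1$ and to $-1$ with probability $\tau/8$ each, and zero otherwise. By Markov's inequality, $|\{\psi\ne0\}|\le\tau$ with probability at least $1/2$. Fix $a$ and a sign. For each positive multiple $j\le q/3$ of five, consider the event that $\epsilon_b$ has this sign for the ten residues $b$ within two of $a+j$ or $a-j$. On this event we can take $h_a^\pm=j/q$. These events are independent. So the second property fails with probability at most $2q(1-(\tau/8)^{10})^{\lfloor q/15\rfloor}$, which tends to zero as $q\to\infty$.
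\end{proof}

We work on the line, with one order $\alpha\in(0,2)$. Let $N$ be a large multiple of $q$, let $B:=N^\alpha$, and let $1\le K\le N^5$. Define
$$
\phi^\pm:=K^{(1\mp\psi)/2},\qquad P_k^\pm(x):=\prod_{j=1}^k\phi^\pm(N^jx),\qquad P_0^\pm:=1.
$$
Then $1\le\phi^\pm\le K$ and $P_k^+P_k^-=K^k$. Every interval of length $2N^{-j}$ contains a closed interval of length $2N^{-j-1}$ on which $\phi^\pm(N^jx)=1$. By nested intervals,
\begin{equation}\label{dense}
D^\pm:=\Big\{x:\ \sup_kP_k^\pm(x)<\infty\Big\}\quad\text{is dense in }\R.
\end{equation}

We now drop the sign from the notation. For $j\ge1$ and $0\le t\le1$, let
$$
R_{j,t}u(x):=B^j\sum_a\chi_a(N^jx)\,\delta\big(u,x,N^{-j}(h_a+t/N)\big).
$$
The jumps of $R_{j,t}$ have length at most $N^{-j}$, and they land where $\phi(N^j\cdot)=1$.

The first two derivatives of $\log P_k$ are bounded by $CN^k\log N$ and $CN^{2k}\log N$. So, for $N$ large and $|h|\le N^{-k-1}$,
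\begin{equation}\label{smooth}
P_k(x+h)\le2P_k(x),\qquad|\delta(P_k,x,h)|\le C(\log N)^2N^{2k}h^2P_k(x).
\end{equation}
Since $N^{\alpha-2}(\log N)^2\to0$, it follows that, for $N$ large,
\begin{equation}\label{fine}
\sum_{j>k}|R_{j,t}P_k|\le\tfrac14B^kP_k.
\end{equation}
If $j\le k$ and $x'$ is a landing point of $R_{j,t}$ from $x$, then
\begin{equation}\label{coarse}
P_k(x')=P_{j-1}(x')P_{k-j}(N^jx')\le2P_{j-1}(x)P_{k-j}(N^jx').
\end{equation}
Finally, for $N^{-j-1}\le|h|<N^{-j}$ and $j\in\Z$, let $[h]$ be $h$ rounded towards zero to a multiple of $N^{-j-2}$.

\begin{lemma}\label{lyapunov}
For $N$ large there is $\epsilon_N>0$ such that the following holds whenever $0<\epsilon\le\epsilon_N$ and $1\le k\le m$.
\begin{enumerate}
\item Let $K=B/\tau$ and $Lu=\epsilon\int\delta(u,\cdot,h)|h|^{-1-\alpha}dh+\sum_{j=1}^m\int_0^1R_{j,t}u\,dt$. Then
$$
LP_k\le B^k\Big(-P_k+2\sum_{j=0}^{k-1}4^{k-j}P_j\Big).
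$$
\item Let $K=64B^2$ and $Lu=\epsilon\int\delta(u,\cdot,[h])|h|^{-1-\alpha}dh+\sum_{j=1}^mR_{j,0}u$. Then
$$
LP_k\le B^k(-P_k+4P_{k-1}).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{smooth}, the range $|h|<N^{-k-1}$ contributes at most $C_NB^kP_k$ to either integral in $h$.

(1) The mean of $\phi$ is at most $\sqrt K+\tau K\le2B$. By \eqref{smooth}, $P_{l-1}$ varies by at most a factor two on each period of $\phi(N^l\cdot)$. So, by induction, the mean of $P_l$ is at most $(4B)^l$. As $t$ runs over $[0,1]$, the point $N^jx'$ in \eqref{coarse} runs over a period of $P_{k-j}$. Hence
$$
\int_0^1R_{j,t}P_k\,dt\le4^{k-j+1}B^kP_{j-1}-2B^jP_k,\qquad1\le j\le k.
$$
For $1\le j\le k$ and $N^{-j-1}\le|h|<N^{-j}$, we have $P_k(x+h)\le2P_{j-1}(x)P_{k-j+1}(N^{j-1}(x+h))$. The last factor has period $N^{-j}$ in $h$, so this range contributes at most $C_N4^{k-j+1}B^kP_{j-1}$. The range $|h|\ge1/N$ contributes at most $C_N(4B)^k$. Add these bounds and \eqref{fine}, with $\epsilon C_N\le1/2$.

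(2) For $t=0$, $N^j(x'-x)$ is a multiple of $1/N$, so $P_{k-j}(N^jx')=P_{k-j}(N^jx)$. By \eqref{coarse},
$$
R_{k,0}P_k\le B^k(4P_{k-1}-2P_k),\qquad\sum_{j<k}R_{j,0}P_k\le2\sum_{j<k}B^jP_k\le\tfrac14B^kP_k.
$$
If $N^{-j-1}\le|h|<N^{-j}$, a jump of size $[h]$ does not change the factors of $P_k$ with index at least $j+2$. It at most doubles the product of those with index less than $j$. So $P_k(x\pm[h])\le2K^2P_k(x)$, and the range $|h|\ge N^{-k-1}$ contributes at most $C_NB^kP_k$. We conclude as before.
\end{proof}

\begin{theorem}[Failure of the H\"older estimate]\label{counter}
In each of the two settings below there are a constant $\Lambda$, linear operators $L^m$ and uniformly bounded functions $u_m\in C^\infty(\R^n)$ such that
$$
L^mu_m=0\quad\text{in }Q_1,
$$
while $u_m\to0$ on one dense subset of $Q_1$ and $u_m\to1$ on another.
\begin{enumerate}
\item We are given $n\ge2$ and $\alpha\in(0,2)^n$. Each $L^m$ has the form \eqref{axes}, with coefficients that are even in $h$ and smooth in $x$.
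\item We are given $n\ge1$, $\sigma\in(0,2)^n$ and $0<\eta\le1/16$. At each point, the L\'evy measure of $L^m$ satisfies \eqref{avg} with $\lambda=1$.
\end{enumerate}
Consequently, for every $n\ge1$ and $\alpha\in(0,2)^n$, Theorems \ref{weak harnack} and \ref{holder} fail for $\cL=\cG(\alpha,\lambda,\Lambda)$ if $\Lambda/\lambda$ is large enough.
\end{theorem}

\begin{proof}
In each setting we construct $L^\pm$ and $W^\pm$ with $L^\pm W^\pm\le1$ and $W^+W^-\ge4^m$.

\medskip
\noindent\textit{Setting {\rm(1)}.} Choose large multiples $N_1,N_2$ of $q$ such that $B_i:=N_i^{\alpha_i}$ both lie in some interval $[B_0,2B_0]$. Let $L^\pm$ act in $x_1$ and in $x_2$ by the operators of Lemma \ref{lyapunov}(1), with parameters $(\alpha_1,N_1)$ and $(\alpha_2,N_2)$. In the other variables, let it act as in \eqref{axes} with $a_i=1$. The measure of $\int_0^1R_{j,t}\,dt$ is supported in $|h|\le N^{-j}$ and has density at most $B^jN^{j+1}$. The sum of these densities is at most $2N|h|^{-1-\alpha}$. So $L^\pm$ has the form \eqref{axes}, with coefficients between two positive constants independent of $m$.

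Let $P_{j,k}(x):=P_j(x_1)P_k(x_2)$, each factor having the parameters of its variable, and set
$$
W:=\sum_{j,k=0}^m\frac{20^{-j-k}}{\max(B_1^j,B_2^k)}\,P_{j,k}.
$$
We have $LP_{0,0}=0$. For $(j,k)\ne(0,0)$, Lemma \ref{lyapunov}(1) gives
$$
\frac{LP_{j,k}}{\max(B_1^j,B_2^k)}\le-P_{j,k}+2\sum_{j'<j}4^{j-j'}P_{j',k}+2\sum_{k'<k}4^{k-k'}P_{j,k'}.
$$
Multiply by $20^{-j-k}$ and add. The positive terms contain each $P_{j,k}$ with total coefficient at most $20^{-j-k}\cdot4\sum_{l\ge1}5^{-l}=20^{-j-k}$. They are all absorbed except the constant one, so $LW\le1$. The terms with $j=k=m$ give
$$
W^+W^-\ge20^{-4m}(2B_0)^{-2m}(B_0/\tau)^{2m}=4^m.
$$

\medskip
\noindent\textit{Setting {\rm(2)}.} Let $\tilde\nu$ be the image of $\nu_\sigma$ under $y\mapsto([y_1],y_2,\dots,y_n)$. This map moves $y$ by a distance of at most $N^{-\alpha_1/2}\|y\|$. So, for $N$ large in terms of $\eta$, the measure $\tilde\nu$ satisfies \eqref{avg} with some positive constants. By the proof of Corollary \ref{averaged}, it also satisfies \eqref{ell}. By homogeneity, the first marginal of $\nu_\sigma$ is a multiple of $|h|^{-1-\alpha_1}dh$.

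Let $L^\pm:=\epsilon L_{\tilde\nu}+\sum_{j=1}^mR_{j,0}^\pm$, with $\epsilon$ small and $R_{j,0}^\pm$ acting in $x_1$. The added measure gives mass at most $Ch^{-\alpha_1}$ to $\{|y_1|\ge h\}$. So \eqref{avg} holds at every point, with constants independent of $m$. Put $W:=\sum_{k=0}^m(4B)^{-k}P_k(x_1)$. By Lemma \ref{lyapunov}(2),
$$
LW\le\sum_{k=1}^m\big(4^{1-k}P_{k-1}-4^{-k}P_k\big)\le1,\qquad W^+W^-\ge(4B)^{-2m}K^m=4^m.
$$

\medskip
\noindent\textit{Conclusion.} Apply Lemma \ref{glue} with $T=2^{m-1}$. It gives an operator $L$ in the same class and a function $v_m$ with $0\le v_m\le1$ and $|Lv_m|\le1$. By \eqref{dense}, each of $W^+$ and $W^-$ stays bounded as $m\to\infty$ at every point of a dense set. Thus $v_m\to1$ on the first set and $v_m\to0$ on the second.

It remains to remove the right-hand side. Let $\omega$ be a smooth even function on $\R$, equal to $0$ on $[0,3]$, to $2$ on $[4,7]$ and to $-2$ on $[8,\infty)$. Put $u_m(x):=v_m(x)+\omega(x_1)$, so that $|Lu_m|\le C$. For $x\in Q_1$,
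$$
J_1(x):=\int_5^6\delta(u_m,x,he_1)\,dh\in[2,6],\qquad J_2(x):=\int_9^{10}\delta(u_m,x,he_1)\,dh\in[-6,-2].
$$
Hence $Lu_m+CJ_1+bJ_2=0$ in $Q_1$, where $b:=(Lu_m+CJ_1)/|J_2|$ is smooth, nonnegative and bounded independently of $m$. The two new terms only add a bounded density on $\{he_1:5\le|h|\le10\}$ to the L\'evy measure. A fixed multiple of the resulting operator is the required $L^m$.

The last assertion follows from setting (1) if $n\ge2$. If $n=1$ it follows from setting (2), where $\alpha=\sigma$.
\end{proof}

\end{document}
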